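\documentclass[11pt]{amsart}
\usepackage{enumerate,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Cut}{\operatorname{Cut}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Dimension and the length of geodesics]{Dimension Dependence of Diameter Bounds for Geodesic Loops and Closed Geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a closed Riemannian $n$-manifold of diameter $D$, the shortest geodesic loop at a point and the second shortest geodesic between two points have length at most $2nD$, by theorems of Rotman and Nabutovsky--Rotman. We show that linear growth in $n$ is necessary, and that it is caused by conjugate points:
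\begin{enumerate}
\item $S^n$ carries metrics for which all closed geodesics are longer than $(\frac{n+1}{2}-\eps)D$, and all geodesic loops at some point are longer than $(\frac{n+3}{2}-\eps)D$;
\item in any dimension, if the geodesics from $p$ of length $\le(2k+4)D$ have index $\le k$, then the second geodesic from $p$ to any point has length $\le 2(k+1)D$;
\item $S^2$ carries metrics for which all closed geodesics are longer than $(\frac94-\eps)D$.
\end{enumerate}
In particular, no bound for the shortest closed geodesic in terms of the diameter can be independent of the dimension.
\end{abstract}
\maketitle

\section{Introduction}

Let $M^n$, $n\ge2$, be a closed connected smooth Riemannian manifold with distance $d$ and diameter $D$. We write $L(M)$ for the least length of a nonconstant closed geodesic. For $p,q\in M$, the \emph{length of the second geodesic}, $l(p,q)$, is the infimum of those $a$ for which at least two geodesics $[0,1]\to M$ from $p$ to $q$ have length $\le a$. The constant geodesic is counted when $p=q$, so $l(p)=l(p,p)$ is the length of a shortest nontrivial geodesic loop at $p$. The \emph{radius} at $p$ is $\rad(p)=\max_xd(p,x)$. A point of the cut locus $\Cut(p)$ is \emph{totally conjugate} if it is conjugate to $p$ along every minimal geodesic.

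Rotman \cite{Ro}, for $p=q$, and Nabutovsky--Rotman \cite{NR2}, in general, proved the curvature-free estimate
\begin{equation}\label{eq-NR}
l(p,q)\le 2nD .
\end{equation}
Their bound for the $m$-th geodesic is $4nm^2D$ (\cite{NR3}). For closed geodesics it is a well-known question, the analogue of Gromov's question for the volume \cite{Gr}, whether $L(M)\le c(n)D$. On $S^2$ this holds with the constants $9$ (Croke \cite{Cr}), $5$ (Maeda \cite{Ma}) and $4$ (Nabutovsky--Rotman \cite{NR1}, Sabourau \cite{Sa}).

Much less is known from below. Round spheres have $L=l(p)=2D$ in every dimension. Balacheff, Croke and Katz \cite{BCK} disproved the conjecture $L\le2D$ by means of Zoll surfaces close to the round one, and we know of no better lower bound. There are spheres of small diameter with only long sweepouts (\cite{FK,Li,AC}), but long sweepouts do not exclude short geodesics. It has thus remained open whether $2n$ in \eqref{eq-NR}, or $c(n)$, can be replaced by an absolute constant (cf. \cite{NR2,NR3}). Our first main result answers both questions.

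\begin{theorem}\label{thm-lower}
For every $n\ge2$ and $\eps>0$ there are a smooth Riemannian metric on $S^n$ and a point $p$ such that
\begin{align}
L(S^n)&>\Big(\frac{n+1}{2}-\eps\Big)D,\label{eq-closed}\\
l(p,q)&>\Big(\frac{n+3}{2}-\eps\Big)D-d(p,q)\quad\text{if }d(p,q)\le\Big(\frac12-\eps\Big)D.\label{eq-second}
\end{align}
There are also a metric on $S^n$ and a point $p$ with $l(p)>(n+1-\eps)\rad(p)$.
\end{theorem}

The second main result locates the source of this growth. It bounds $l(p,q)$ by a weighted perimeter of the triangles $pxq$, where $x$ runs over the cut locus. The weight counts conjugate points.

\begin{theorem}\label{thm-upper}
Let $p,q\in M$ and let $k\ge0$ be an integer. Assume either that $k=n-1$, or that every geodesic from $p$ of length $\le(2k+4)D$ has Morse index $\le k$. Then
\begin{equation}\label{eq-upper}
l(p,q)\le\max_{x\in\Cut(p)}\{d(p,x)+(2k+1)d(x,q)\}\le2(k+1)D .
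\end{equation}
\end{theorem}

The case $k=n-1$ is essentially \eqref{eq-NR}. What is new in Theorem \ref{thm-upper} is that the dimension may be replaced by the index. Together the two theorems determine the order of the optimal constants.

\begin{corollary}\label{cor-order}
With suprema taken over all closed Riemannian $n$-manifolds and all their points,
$$\frac{n+3}{2}\le\sup\frac{l(p)}{D}\le\sup\frac{l(p,q)}{D}\le2n,\qquad n+1\le\sup\frac{l(p)}{\rad(p)}\le2n,$$
and $\sup L(M)/D\ge\frac{n+1}{2}$.
\end{corollary}

In particular, for no $m\ge2$ is the length of the $m$-th geodesic bounded by a multiple of $D$ that depends on $m$ alone. For $n\le3$ the constant in \eqref{eq-closed} does not exceed $2$. In these dimensions a simpler construction does better.

\begin{theorem}\label{thm-low-dim}
For every $\eps>0$ there are a smooth metric on $S^2$ and a point $p$ with $L(S^2)>(\frac94-\eps)D$ and $l(p)>(\frac{11}{4}-\eps)D$. There is a smooth metric on $S^3$ with $L(S^3)>(\frac4{\sqrt3}-\eps)D$.
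\end{theorem}

\begin{remark}
We do not find the exact constants in Corollary \ref{cor-order}. Nor do we decide whether $\sup L(M)/D$ is finite for a fixed $n\ge3$.
\end{remark}

We now explain the ideas behind the proofs. A first bound on $l(p,q)$ comes from the two-point version of Klingenberg's lemma. It is due to Innami--Shiohama--Soga and to Xu, who used it in \cite{Xu2} to estimate the convexity and injectivity radii without curvature bounds.

\begin{lemma}[\cite{ISS,Xu1}, see Lemma 3.3 in \cite{Xu2}]\label{lem-kling}
Let $x_0\ne q$ be a local minimum of the perimeter $d(p,x)+d(x,q)+d(p,q)$ over $x\in\Cut(p)$. If $x_0$ is not totally conjugate, then some minimal geodesic from $p$ to $x_0$ and some minimal geodesic from $x_0$ to $q$ join without a corner.
\end{lemma}

In every dimension this gives the bound $2D-d(p,q)$ of the round sphere, unless the perimeter is least at a totally conjugate point (Proposition \ref{prop-kling}). So the problem is to find out how much length conjugate points can cost.

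Theorem \ref{thm-upper} also involves the perimeter on the cut locus, but allows the leg from $x$ to $q$ to be used several times. If there is no short second geodesic, then a family of paths from $p$ to $x$ can be contracted by carrying it to $q$ and back. Doing so $k+1$ times over the whole cut locus would kill the fundamental class of $M$. The contraction step goes back to \cite{Ro,NR2}.

In the examples for Theorem \ref{thm-lower}, by Lemma \ref{lem-kling}, the perimeter must keep decreasing along the cut locus until it reaches a conjugate edge. We take for $p$ the collapsed boundary of a box. Given a box of one dimension less, we multiply it by a long interval and let the fibers shrink slowly along the interval. The cut locus then slopes, and a trajectory can close up only by visiting the wide end. We place that end behind a collar of width $1$, in which the fibers are so large that a short trajectory makes almost no progress in them. Each new dimension then adds $1$ to the length of the shortest loop, while all points stay within distance $1$ of the boundary. The lengths in this model are estimated directly, by separation of variables.

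\begin{remark}
We smooth the box by a potential and use its Jacobi metric. The relation between brake orbits and geodesics in this metric is classical (\cite{Se}, see also \cite{GGP}). Shallow discs with long boundary were used to keep the diameter small in \cite{FK,Li}. The count of actions in Lemma \ref{lem-action} resembles that for concave toric domains (\cite{GH}), and the proof of Theorem \ref{thm-low-dim} uses a smooth form of the balance of normals along a closed billiard trajectory (cf. \cite{BB}).
\end{remark}

Section 2 collects what we need on path spaces and Jacobi metrics. Theorem \ref{thm-upper} is proved in Section 3. The examples of Theorems \ref{thm-lower} and \ref{thm-low-dim} are constructed in Section 4, which does not depend on Section 3.

\section{Preliminaries on Path Spaces and Jacobi Metrics}

Cohomology is taken with coefficients in $\mathbb Z_2$. Fix $p\in M$. For $x\in M$ and $a>0$, let $\Omega^a(x)$ be the space of piecewise smooth paths $c:[0,1]\to M$ from $p$ to $x$ with energy $E(c)=\int|c'|^2<a^2$.

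We recall the finite dimensional model from \cite[\S16]{Mi}. Given $\Lambda>0$, choose $N$ with $\Lambda/\sqrt N<\inj(M)$. For $a\le\Lambda$, let $X^a(x)\subset\Omega^a(x)$ consist of the paths that are geodesic on each interval $[\frac{i-1}{N},\frac iN]$. It is an open subset of $M^{N-1}$ and a deformation retract of $\Omega^a(x)$. On it $E$ is smooth, the sets $\{E\le b^2\}$ with $b<a$ are compact, and the critical points of $E$ are the geodesics, with their usual index and nullity.

\begin{lemma}\label{lem-path}
Let $x,y\in M$ and $a>0$.
\begin{enumerate}[(\ref{lem-path}.1)]
\item The inclusion $\Omega^a(x)\subset\Omega^{a+2d(x,y)}(x)$ is homotopic to a map that factors through $\Omega^{a+d(x,y)}(y)$.
\item If $d(p,y)<a\le l(p,y)$, then $\Omega^a(y)$ has trivial reduced cohomology.
\item If $y$ is a regular value of $\exp_p$ and all geodesics from $p$ to $y$ of length $<a$ have index $\le k$, then $H^\nu(\Omega^a(y))=0$ for $\nu>k$.
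\end{enumerate}
\end{lemma}

\begin{proof}
Append a geodesic of length $b$ to a path of energy $<a^2$, dividing the parameter interval in the ratio $a:b$. The result has energy $<(a+b)^2$. For (\ref{lem-path}.1), append in this way a minimal geodesic $\sigma$ from $x$ to $y$, and then its reverse. Replacing $\sigma$ by its initial subsegments gives the homotopy.

In (\ref{lem-path}.2) the only critical point of $E$ on $X^a(y)$ is its minimum. The negative gradient flow moves any compact set into a coordinate ball around that point. So $X^a(y)$ is weakly contractible.

In (\ref{lem-path}.3), $E$ is a Morse function on $X^a(y)$, and this space has the homotopy type of a CW complex of dimension $\le k$.
\end{proof}

Next let $g$ be a Riemannian metric on $\R^n$, and let $U\ge0$ be a smooth proper function. We call $(g,U)$ \emph{admissible} if
\begin{equation}\label{eq-adm}
\sum_ix_i\,\partial_iU\ge U .
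\end{equation}
In this case $U(0)=0$, and $dU\neq0$ wherever $U>0$. For $0<\delta<1$, every ray from $0$ crosses $\Sigma_\delta=\{U=1-\delta\}$ exactly once, and transversally. So $K_\delta=\{U\le1-\delta\}$ is a smooth star-shaped ball.

Consider the Hamiltonian $H(x,\xi)=|\xi|_g^2+U(x)$. Identifying vectors with covectors, its equations are $\dot x=2\xi$ and $\nabla_t\xi=-\nabla U$. The \emph{action} of a solution is
$$\int\xi\cdot dx=2\int|\xi|^2dt\ge0 .$$
By the Maupertuis principle (\cite[\S45]{Ar}), the solutions of energy $1$ in $\{U<1\}$ are, up to parametrization, the geodesics of the \emph{Jacobi metric}
$$g_J=(1-U)g\le g,$$
and their action is their $g_J$-length.

A \emph{returning orbit} is a solution of energy $1$ on an interval $[0,\tau]$, $\tau>0$, which is either \emph{periodic}, $(x,\xi)(\tau)=(x,\xi)(0)$, or a \emph{brake orbit}, $\xi(0)=\xi(\tau)=0$.

\begin{lemma}\label{lem-arcs}
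Let $(g,U)$ be admissible, let every returning orbit have action $\ge A$, and let $\eps>0$. Then for all sufficiently small $\delta>0$:
\begin{enumerate}[(\ref{lem-arcs}.1)]
\item along a $g_J$-geodesic tangent to $\Sigma_\delta$, the second derivative of $U$ at the point of tangency is negative;
\item every nonconstant $g_J$-geodesic segment in $K_\delta$ with both ends on $\Sigma_\delta$ has length $>A-\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
The level $\{H=1\}$ is compact, so $|\dot U|\le C_0$ along its solutions, for some $C_0$. Also $\ddot U=4\operatorname{Hess}U(\xi,\xi)-2|\nabla U|^2$. Since $|\xi|^2=1-U$ and $\nabla U\ne0$ on $\{\frac12\le U\le1\}$, there are $c,C>0$ such that
\begin{equation}\label{eq-concave}
\ddot U\le-c+C|\xi|^2\quad\text{on }\{H=1\}.
\end{equation}
Put $\delta_0=\min\{\frac{c}{2C},\frac12\}$ and let $\delta\le\delta_0$. On $\Sigma_\delta$ we have $|\xi|^2=\delta$, so $\ddot U<0$. At a critical point this sign does not depend on the parametrization, which proves (\ref{lem-arcs}.1).

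Suppose that (\ref{lem-arcs}.2) fails for a sequence $\delta_i\to0$. Parametrize the offending segments as solutions on $[0,\tau_i]$. Along each of them $U$ attains its minimum at an interior time. There $\ddot U\ge0$, so $U\le1-2\delta_0$ by \eqref{eq-concave}. Hence $\tau_i\ge\delta_0/C_0$. Integrating \eqref{eq-concave} gives $c\tau_i\le2C_0+\frac C2(A-\eps)$.

A subsequence therefore converges to a solution on some $[0,\tau]$ with $\tau>0$. Since $|\xi|^2=\delta_i$ at both ends of the $i$-th segment, the limit is a brake orbit. Its action is at most $A-\eps$, a contradiction.
\end{proof}

\section{The Perimeter on the Cut Locus}

We first record the bound that comes from Lemma \ref{lem-kling} itself.

\begin{proposition}\label{prop-kling}
Let $q\notin\Cut(p)$. If $d(p,\cdot)+d(\cdot,q)$ attains its minimum over $\Cut(p)$ at a point $x_0$ that is not totally conjugate, then
$$l(p,q)\le2D-d(p,q).$$
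\end{proposition}

\begin{proof}
Lemma \ref{lem-kling} gives a geodesic from $p$ to $q$ through $x_0$, of length $d(p,x_0)+d(x_0,q)$. It is not minimal, because it has a cut point of $p$ in its interior. Prolong the minimal geodesic from $p$ to $q$ up to its cut point $x$; if $q=p$, let $x$ be any cut point. Then
$$d(p,x_0)+d(x_0,q)\le d(p,x)+d(x,q)=2d(p,x)-d(p,q),$$
and $d(p,x)\le D$.
\end{proof}

To deal with conjugate cut points we use the Leray spectral sequence in the following form (\cite[IV.6]{Br}). Let $\rho:Z\to C$ be a map of compact Hausdorff spaces, and let $Y\subset Z$ be closed. There is a first quadrant spectral sequence
$$E_2^{\mu,\nu}=H^\mu(C;\mathcal H^\nu)\ \Longrightarrow\ \check H^{\mu+\nu}(Z,Y),$$
natural for maps of pairs over $C$. The stalk of the sheaf $\mathcal H^\nu$ at $x$ is the \v Cech cohomology $\check H^\nu(\rho^{-1}(x),\rho^{-1}(x)\cap Y)$.

\begin{proof}[Proof of Theorem \ref{thm-upper}]
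Put $C=\Cut(p)$ and
$$a_j(x)=d(p,x)+2j\,d(x,q),\qquad j=0,\dots,k+1 .$$
Suppose that \eqref{eq-upper} fails. This means that
\begin{equation}\label{eq-contra}
a_k(x)+d(x,q)<l(p,q)\quad\text{for all }x\in C .
\end{equation}
We use broken geodesics as in Section 2, with $\Lambda=(2k+4)D$. Note that $a_{k+1}<\Lambda$.

Let $Y_j$ be the set of broken geodesics $c$ from $p$ with $c(1)\in C$ and $E(c)\le a_j(c(1))^2$. It is a compact subset of $M^N$. Let $Y_j(x)$ be its fiber over $x\in C$, which is nonempty since it contains the minimal geodesics. Let $Z_j$ be the mapping cylinder of the endpoint map $Y_j\to C$. It is obtained from $Y_j\times[0,1]$ by collapsing each $Y_j(x)\times\{1\}$ to the point $x$, and it contains $Y_j$ as $Y_j\times\{0\}$.

\smallskip
\emph{Step 1: the restriction $\check H^n(Z_{k+1},Y_{k+1})\to\check H^n(Z_0,Y_0)$ is not zero.}

Evaluation $(c,t)\mapsto c(t)$ defines maps $(Z_j,Y_j)\to(M,p)$ that are compatible with the inclusions. The set $Y_0$ consists of the minimal geodesics from $p$ to its cut points. Every point outside $C\cup\{p\}$ lies on exactly one of them. So evaluation induces a homeomorphism $Z_0/Y_0\to M$. The generator of $H^n(M,p)$ therefore pulls back to a class on $(Z_{k+1},Y_{k+1})$ with nonzero restriction to $(Z_0,Y_0)$.

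\smallskip
\emph{Step 2: for $x\in C$ and $j\le k$, the inclusion $Y_j(x)\subset Y_{j+1}(x)$ is zero on reduced \v Cech cohomology.}

The open sets $X^{a_j(x)+\eps}(x)$ form a neighborhood basis of the compact set $Y_j(x)$. By continuity of \v Cech cohomology,
\begin{equation}\label{eq-limit}
\check H^*(Y_j(x))=\varinjlim_{\eps\to0}H^*\big(\Omega^{a_j(x)+\eps}(x)\big).
\end{equation}
By (\ref{lem-path}.1), the inclusion $\Omega^{a_j(x)+\eps}(x)\subset\Omega^{a_{j+1}(x)+\eps}(x)$ factors up to homotopy through $\Omega^{b}(q)$, where $b=a_j(x)+\eps+d(x,q)$. For small $\eps$ we have $d(p,q)<b<l(p,q)$ by \eqref{eq-contra}. Now apply (\ref{lem-path}.2).

\smallskip
\emph{Step 3: under the index hypothesis, $\check H^\nu(Y_{k+1}(x))=0$ for $\nu>k$.}

Write $a=a_{k+1}(x)$, and let $a+3\eps<\Lambda$. By Sard's theorem there is a regular value $y$ of $\exp_p$ with $d(x,y)<\eps$. By (\ref{lem-path}.1), the inclusion $\Omega^{a+\eps}(x)\subset\Omega^{a+3\eps}(x)$ factors up to homotopy through $\Omega^{a+\eps+d(x,y)}(y)$. By (\ref{lem-path}.3) it is zero on $H^\nu$ for $\nu>k$. The assertion follows from \eqref{eq-limit}.

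\smallskip
\emph{Step 4: the contradiction.}

Consider the Leray spectral sequence of $(Z_j,Y_j)$ over $C$. The fiber of $Z_j$ over $x$ is the cone on $Y_j(x)$. So the stalk of $\mathcal H_j^\nu$ at $x$ is the reduced \v Cech cohomology of $Y_j(x)$ in degree $\nu-1$. Let $F_j^\mu$ be the decreasing filtration of $\check H^n(Z_j,Y_j)$, with $F^\mu_j/F^{\mu+1}_j=E_\infty^{\mu,n-\mu}$ and with $F_j^\mu$ the whole group for $\mu\le0$.

The fibers are nonempty, so $\mathcal H_0^0=0$ and $F_0^n=0$. Next, $F_{k+1}^{n-k-1}$ is the whole group. This is trivial if $k=n-1$, and it follows from Step 3 otherwise. By Step 2 the sheaf maps $\mathcal H^\nu_{j+1}\to\mathcal H^\nu_j$ vanish. Hence restriction is zero on $E_2$ and on $E_\infty$, and it sends $F^\mu_{j+1}$ into $F^{\mu+1}_j$.

The composite of the $k+1$ restrictions thus sends $\check H^n(Z_{k+1},Y_{k+1})$ into $F_0^n=0$. This contradicts Step 1.
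\end{proof}

\section{Spheres without Short Closed Geodesics}

We begin by turning an admissible pair into a smooth sphere. The boundary $\Sigma_\delta$ is closed up by a thin cap, whose length $s$ can be prescribed.

\begin{proposition}\label{prop-cap}
Let $(g,U)$ be admissible on $\R^n$, let every returning orbit have action $\ge A$, and let $s,\eps>0$. There are $\delta\in(0,1)$, a smooth metric on $S^n$ and a point $p$ such that the closed ball $B$ of radius $s$ about $p$ has the following properties.
\begin{enumerate}[(\ref{prop-cap}.1)]
\item The closure of $S^n\setminus B$ is isometric to $(K_\delta,g_J)$, with $\partial B=\Sigma_\delta$.
\item Any two points of $B$ are at distance $\le s+\eps$, and any two points of $\partial B$ are at distance $\le\eps$.
\item $L(S^n)\ge A-\eps$, and $l(p,q)\ge A-\eps+2s-d(p,q)$ for all $q\in B$.
\end{enumerate}
\end{proposition}

\begin{proof}
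Take $\delta$ from Lemma \ref{lem-arcs}. Identify $\Sigma_\delta$ with $S^{n-1}$ by radial projection, and let $g_0$ be the unit round metric. In Fermi coordinates about $\Sigma_\delta$ we have $g_J=dr^2+h_r$, where $r=s$ on $\Sigma_\delta$ and $r$ increases into $K_\delta$.

For any metric of the form $dr^2+h_r$, along a geodesic $\gamma$,
\begin{equation}\label{eq-r}
(r\circ\gamma)''=\tfrac12(\partial_rh_r)(v,v),
\end{equation}
where $v$ is the component of $\gamma'$ tangent to the level set of $r$. So (\ref{lem-arcs}.1) says that $\partial_rh_r>0$ at $r=s$. Choose $0<\eta<\min\{s,\eps/4\}$ such that $h_r$ is defined and $\partial_rh_r>0$ on $[s-\eta,s]$. Then choose $0<\beta<\eps/(2\pi)$ with $\beta^2g_0<h_r$ on that interval.

Let $\psi(r)=\beta\tanh(r/\beta)$. Let $\chi$ be smooth and nondecreasing, with $\chi=0$ for $r\le s-\frac34\eta$ and $\chi=1$ for $r\ge s-\frac14\eta$. Put
$$\tilde h_r=\chi h_r+(1-\chi)\psi^2g_0,\qquad0<r\le s .$$
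Then
$$\partial_r\tilde h_r=\chi'(h_r-\psi^2g_0)+\chi\,\partial_rh_r+2(1-\chi)\psi\psi'g_0>0 .$$
Since $\psi$ is odd and $\psi'(0)=1$, the metric $dr^2+\tilde h_r$ is smooth on a closed ball $B$, whose center we call $p$. It agrees with $g_J$ near $r=s$. Gluing $B$ to the star-shaped ball $K_\delta$ gives a smooth metric on the standard sphere. We have $r=d(p,\cdot)$ on $B$, and (\ref{prop-cap}.1) holds.

Take two points of $B$ at levels $r_1,r_2$. Move both radially to the level $\min\{r_1,r_2,s-\eta\}$, which is a round sphere of radius $<\beta$ or the point $p$, and join them there. This path has length at most $|r_1-r_2|+2\eta+\pi\beta$, which proves (\ref{prop-cap}.2).

By \eqref{eq-r}, $r$ has no maximum on a closed geodesic in $B$, so $B$ contains no closed geodesic. A closed geodesic that misses the interior of $B$ is a periodic orbit, and has length $\ge A$. Any other closed geodesic contains a nonconstant segment in $K_\delta$ with both ends on $\Sigma_\delta$. By (\ref{lem-arcs}.2) it has length $>A-\eps$.

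Finally, let $q\in B$. The radial segment is the only geodesic from $p$ to $q$ of length $\le s$. Any other one runs radially for length $s$ and then enters the interior of $K_\delta$. It needs length $>A-\eps$ to come back to $\partial B$, and at least $s-d(p,q)$ more to reach $q$.
\end{proof}

We now define the system used for Theorem \ref{thm-lower}. Fix $0<\eps\le(n+1)^{-2}$, and put $T=1/\eps$. For $a>0$, let $V_a:\R\to[0,\infty)$ be a smooth convex function with
$$V_a^{-1}(0)=[0,a],\qquad V_a(-\eps)\ge1,\qquad V_a(a+\eps)\ge1 .$$
Let $w:\R\to(0,1+\eps)$ be a smooth function with
$$w'=0\text{ on }(-\infty,0],\qquad w'>0\text{ on }(0,\infty),\qquad w(1-\eps)\le\eps^2,\qquad w(1)=1 .$$
Define Hamiltonians $H_k$ on $T^*\R^k$, $1\le k\le n$, by
\begin{equation}\label{eq-H}
H_1=\xi_1^2+V_2(x_1),\qquad H_k=\xi_k^2+V_T(x_k)+w(x_k)H_{k-1} .
\end{equation}
Thus $H_k=|\xi|^2_{g_k}+U_k$, where $g_1=dx_1^2$, $U_1=V_2$, and
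$$g_k=dx_k^2+w(x_k)^{-1}g_{k-1},\qquad U_k=V_T(x_k)+w(x_k)U_{k-1}.$$

\begin{lemma}\label{lem-depth}
The pair $(g_k,U_k)$ is admissible, and every point of $\R^k$ is joined to $\{U_k\ge1\}$ by a path of $g_k$-length $\le1+\eps$.
\end{lemma}

\begin{proof}
Convexity gives $tV_a'(t)\ge V_a(t)$. So both assertions hold for $k=1$, and we argue by induction. The function $U_k$ is proper because $w\ge w(0)>0$. Since $tw'(t)\ge0$,
$$\sum_{i\le k}x_i\partial_iU_k\ge x_kV_T'(x_k)+w(x_k)\sum_{i<k}x_i\partial_iU_{k-1}\ge U_k .$$

If $x_k\le-\eps$, then $U_k\ge1$ already. If $-\eps<x_k\le1$, decrease $x_k$ to $-\eps$. If $x_k>1$, keep $x_k$ fixed and move the other coordinates to $\{U_{k-1}\ge1\}$. As $w(x_k)>1$, this path is no longer for $g_k$ than for $g_{k-1}$, and it ends in $\{U_k\ge1\}$.
\end{proof}

\begin{lemma}\label{lem-action}
Every periodic solution of $H_k$ with energy $h>0$ has action at least $A_k\sqrt h$, where
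$$A_k=2(k+1)(1-2\eps)^{k-1}.$$
Consequently every returning orbit of $H_n$ has action at least $A_n/2$.
\end{lemma}

\begin{proof}
For $k=1$ the solution crosses $[0,2]$ in both directions with $|\xi_1|=\sqrt h$. So its action is at least $4\sqrt h$.

Let $k\ge2$, and assume the estimate for $k-1$. The function $H_{k-1}$ Poisson commutes with $H_k$, so it has a constant value $\theta h\ge0$ along the solution. The first $k-1$ pairs of coordinates satisfy the equations of $H_{k-1}$, multiplied by the positive factor $w(x_k(t))$. After a change of time they form a periodic solution of $H_{k-1}$. Therefore
\begin{equation}\label{eq-inner}
\int\sum_{i<k}\xi_i\,dx_i\ge A_{k-1}\sqrt{\theta h}.
\end{equation}

The last pair $(x_k,\xi_k)$ is a periodic solution, with energy $h$, of the Hamiltonian $\xi_k^2+W(x_k)$, where $W=V_T+\theta h\,w$. The function $W$ is proper, nonincreasing on $(-\infty,0]$ and nondecreasing on $[0,\infty)$. Its only critical value is $W(0)$. So if $W(0)<h$, then $x_k$ runs back and forth across the whole interval $\{W\le h\}$, and
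\begin{equation}\label{eq-outer}
\int\xi_k\,dx_k\ge2\int_{\{W\le h\}}\sqrt{h-W(t)}\,dt .
\end{equation}
The left sides of \eqref{eq-inner} and \eqref{eq-outer} are nonnegative in any case, and their sum is the action. There are three cases.

\emph{Case 1: $\theta\le1-2\eps$.} On $[0,T]$ we have $W\le(1-2\eps)(1+\eps)h\le(1-\eps)h$. By \eqref{eq-outer} the action is at least
$$2T\sqrt{\eps h}=2\sqrt{h/\eps}\ge2(n+1)\sqrt h\ge A_k\sqrt h .$$

\emph{Case 2: $1-2\eps<\theta<1/\eps$.} On $[0,1-\eps]$ we have $W\le\theta\eps^2h\le\eps h$. By \eqref{eq-inner} and \eqref{eq-outer} the action is at least
$$\big(A_{k-1}\sqrt{1-2\eps}+2(1-\eps)^{3/2}\big)\sqrt h\ge(1-2\eps)(A_{k-1}+2)\sqrt h\ge A_k\sqrt h .$$

\emph{Case 3: $\theta\ge1/\eps$.} By \eqref{eq-inner} the action is at least $2A_{k-1}\sqrt h\ge A_k\sqrt h$.

This completes the induction. A brake orbit on $[0,\tau]$ is continued to $[\tau,2\tau]$ by $(x(2\tau-t),-\xi(2\tau-t))$. The result is a periodic solution with twice the action, which gives the last assertion.
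\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-lower}]
Apply Proposition \ref{prop-cap} to $(g_n,U_n)$, with
$$A=A_n/2=(n+1)(1-2\eps)^{n-1}.$$
A path from a point of $K_\delta$ to $\{U_n\ge1\}$ meets $\Sigma_\delta$, and $g_J\le g_n$ until it does. By Lemma \ref{lem-depth}, every point of $S^n\setminus B$ is therefore within distance $1+\eps$ of $\partial B$. With (\ref{prop-cap}.2) we obtain
$$\rad(p)\le s+1+\eps,\qquad D\le\max\{2+3\eps,\ s+1+2\eps\}.$$

For $s=1$ we have $D\le2+3\eps$. By (\ref{prop-cap}.3), $L(S^n)\ge A-\eps$, and $l(p,q)+d(p,q)\ge A+2-\eps$ whenever $d(p,q)\le1$. For $s=\eps$ we have $\rad(p)\le1+2\eps$ and $l(p)\ge A$. Since $A\to n+1$ as $\eps\to0$, all three assertions follow.
\end{proof}

Corollary \ref{cor-order} now follows from Theorem \ref{thm-lower} and from Theorem \ref{thm-upper} with $k=n-1$. For $q=p$ the latter reads $l(p)\le2n\rad(p)$.

\begin{remark}
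For small $\eps$, the first metric of Theorem \ref{thm-lower} has $l(p)>2D$. By Proposition \ref{prop-kling}, all nearest cut points of $p$ are then totally conjugate. So the hypothesis on conjugate points in that proposition cannot be dropped, even if $2D$ is replaced by a larger absolute multiple of $D$.
\end{remark}

In low dimensions we replace the warped box by a flat regular simplex.

\begin{proof}[Proof of Theorem \ref{thm-low-dim}]
Let $u_0,\dots,u_n\in\R^n$ be unit vectors with $\langle u_i,u_j\rangle=-1/n$ for $i\ne j$. Up to scale, $\sum u_i=0$ is their only linear relation. Put
$$\sigma_n=\max_{I\subset\{0,\dots,n\}}\Big|\sum_{i\in I}u_i\Big|=\max_m\sqrt{\frac{m(n+1-m)}{n}},$$
so that $\sigma_2=1$ and $\sigma_3=2/\sqrt3$. Let $V\ge0$ be smooth and convex, with $V^{-1}(0)=(-\infty,0]$ and $V(\eps)=1$. Let $g$ be the Euclidean metric, and
$$U(x)=\sum_iV(t_i),\qquad t_i=\langle x,u_i\rangle-1 .$$
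Then $\langle x,\nabla U\rangle=\sum V'(t_i)(1+t_i)\ge U$, so $(g,U)$ is admissible. On $\{U\le1\}$ all $t_i\le\eps$, and convexity gives
\begin{equation}\label{eq-virial}
\langle x,\nabla U\rangle\ge\sum_iV'(t_i)\ge U/\eps .
\end{equation}

Take a returning orbit on $[0,\tau]$ with action $\mathcal A$. Both $\xi$ and $\langle x,\xi\rangle$ have equal values at its two ends. Since $\dot\xi=-\sum V'(t_i)u_i$, the integrals $\int V'(t_i)\,dt$ all have the same value $J$. Since $\frac{d}{dt}\langle x,\xi\rangle=2|\xi|^2-\langle x,\nabla U\rangle$, we have $\mathcal A=\int\langle x,\nabla U\rangle dt$. So \eqref{eq-virial} yields
$$\mathcal A\ge(n+1)J\quad\text{and}\quad2\int|\xi|^2dt\ge\frac1\eps\int(1-|\xi|^2)\,dt .$$
The second inequality shows that $\max|\xi|^2\ge1/(1+2\eps)$.

Any two values of $\xi$ differ by $\pm\sum\mu_iu_i$ with $0\le\mu_i\le J$, and hence by at most $\sigma_nJ$ in norm. Moreover $0$ lies in the convex hull of these values: $\xi(0)=0$ for a brake orbit, and $\int\xi\,dt=0$ for a periodic one. Thus $\max|\xi|\le\sigma_nJ$, and
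$$\mathcal A\ge A:=\frac{n+1}{\sigma_n\sqrt{1+2\eps}} .$$

Apply Proposition \ref{prop-cap} with $s=\frac{n-1}{n+1}$. For $x\in K_\delta$ put
$$e(x)=1+\eps-\max_i\langle x,u_i\rangle\le1+\eps .$$
Moving from $x$ along a maximizing $u_i$ shows that $d(x,\partial B)\le e(x)$. The simplex $\{\max_i\langle x,u_i\rangle\le1\}$ has vertices $-nu_i$, so $|x|\le n(1+\eps-e(x))$.

Let $x,y\in K_\delta$ and $e=e(x)+e(y)$. We may join $x$ to $y$ through $B$, or by the straight segment, since $K_\delta$ is convex. Hence
$$d(x,y)\le\min\{e+\eps,\ n(2+2\eps-e)\}\le\frac{n(2+3\eps)}{n+1},$$
where the last step averages the two terms with weights $n:1$. If one of the points lies in $B$, their distance is at most $s+1+2\eps$. Therefore $D\le\frac{2n}{n+1}+3\eps$.

As $\eps\to0$, the bounds in (\ref{prop-cap}.3) and the bound on $D$ tend to
$$L\ge3,\quad l(p)\ge\tfrac{11}{3},\quad D\le\tfrac43\qquad(n=2),$$
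$$L\ge2\sqrt3,\quad D\le\tfrac32\qquad(n=3).$$
These give the ratios $\frac94$, $\frac{11}{4}$ and $\frac{4}{\sqrt3}$.
\end{proof}

\end{document}
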